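\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\SS{\mathbb S}
\def\cL{\mathcal L}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cS{\mathcal S}
\def\cN{\mathcal N}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\bj{\mathbf j}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Periodic Lorentz gas \& pencil-beam channeling]
{Pencil-beam channeling in the periodic Lorentz gas with long-range forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a classical particle in a lattice of repulsive centers with the untruncated potential $|x|^{-k}$, for every $k>0$ and in every dimension $d\geq2$. We prove that, in the Boltzmann--Grad limit, a positive fraction of the particles moves quasi-periodically and keeps its velocity for all time, up to a vanishing error. Hence no linear Boltzmann, fractional Fokker--Planck or Landau equation describes the limit. The proof is a KAM argument in Fermi pencil-beam coordinates.
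\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Lorentz gas describes independent classical particles, such as electrons or ions, traveling among fixed scatterers. The density $u(t,x,v)$ of particles with position $x\in\RR^d$ and velocity $v\in\RR^d$ obeys the Liouville equation
\begin{equation}\label{liouville}
\partial_tu+v\cdot\nabla_xu-\sum_{z\in\mathcal C}\nabla\phi(x-z)\cdot\nabla_vu=0,
\end{equation}
where $\mathcal C$ is the set of scatterers and $\phi$ is the potential of one of them. In the \emph{Boltzmann--Grad limit} the scatterers shrink and their number grows, so that the distance between two large deflections stays of order one. The problem is to find the limiting evolution of $u$.

For Poisson distributed scatterers of finite range, the limit solves a linear Boltzmann equation \cite{Ga,Sp,BBS}. For inverse power laws the collision kernel is not integrable, and the kinetic equation is of fractional Fokker--Planck type. Desvillettes and Pulvirenti \cite{DP} derived it from a random gas with a truncation that disappears in the limit. General long-range potentials, and the linear Landau equation for Coulomb forces, are discussed in \cite{NSV}.

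When $\mathcal C$ is a lattice, the limit is well understood for scatterers of compact support. The fraction of particles that are still undeflected at time $t$ decays like $1/t$ (see \cite{BGW,Go}), and Golse \cite{Go} deduced that the linear Boltzmann equation fails. The correct limit is a random flight on an extended phase space \cite{CG,MS1,MS2,LM}. For spherical scatterers it spreads at the rate $\sqrt{t\log t}$ \cite{MT}.

Marklof and Str\"ombergsson list long-range potentials among the open problems of this theory, and note that power laws had been studied only for random configurations \cite[\S5.6.5]{MS2}. The results above on lattices all rest on exactly straight free flights, which a power law does not allow. Even the validity of the linear Boltzmann equation is then in question again. Every particle undergoes infinitely many small deflections per unit time in the limit, and these might erase all memory of the lattice.

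This paper answers that question in the negative, for all repulsive power laws. The failure is stronger than for hard spheres: the fraction of undeflected particles does not decay at all. The mechanism is \emph{planar channeling}, the confinement of a fast particle between two crystal planes \cite{Li}.

Channeling along a fixed family of planes has been justified over long finite times in \cite{Du,DEG}. Stable motions in soft repulsive potentials were constructed in \cite{Do,TR,RT}. To our knowledge, none of these works gives a volume of stable motions that survives in the limit. Indeed, any fixed family of planes captures a vanishing set of directions. For smooth periodic potentials, KAM theory applies directly at high energy \cite{AK}, but its tori cover the whole configuration space and so cannot exist when the potential is infinite at the lattice points. We use instead a diverging number of families of planes, of diverging index, with estimates that are uniform over all of them.

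Our argument resembles the method used by Bal and Palacios \cite{BP} for the fractional Fokker--Planck equation. They stretch the transversal variables of a narrow beam until it obeys a Fermi equation that is free of the small parameter, and they treat broad sources by superposing such beams. We take two analogous steps for \eqref{liouville}.

\subsection{Periodic Lorentz gas with long-range forces}
Let $d\geq2$. Let $\cL\subset\RR^d$ be a lattice of covolume one, $\cL^*$ its dual, and $\TT=\RR^d/\cL$. For $k>0$ we define the periodic potential by the Ewald formula
\begin{equation}\label{ewald}
V(x):=\int_0^\infty b(\mu)\,\mu^{\frac k2-1}\Big(\sum_{z\in\cL}e^{-\pi\mu|x-z|^2}-\mu^{-\frac d2}\mathbf 1_{\mu<1}\Big)d\mu ,
\end{equation}
where $b$ is real and measurable and, for some $C>0$,
\begin{equation}\label{profile}
|b(\mu)|\leq C(1+\mu^{-C}),\qquad b_\infty:=\lim_{\mu\to\infty}b(\mu)>0 .
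\end{equation}
The main example is the constant $b=\pi^{k/2}/\Gamma(k/2)$, which gives the inverse power law. For $k>d-1$ one then has $\nabla V(x)=\sum_{z}\nabla|x-z|^{-k}$, with absolute convergence. For smaller $k$, \eqref{ewald} is the usual definition with a neutralizing background. The exponent $k=d-2$ is the Coulomb case. Condition \eqref{profile} also allows the screened Coulomb and Lennard-Jones potentials, with range proportional to the lattice spacing.

The function $V$ is smooth away from $\cL$ and tends to $+\infty$ on $\cL$. Hence, for $\delta>0$, the Hamiltonian
\[
H_\delta(x,v):=\tfrac12|v|^2+\delta V(x)
\]
has a complete flow $(x_t,v_t)$. Given a lattice spacing $r=r(\delta)$, we denote by $u_\delta$ the solution to
\begin{equation}\label{scaled}
\partial_tu_\delta+v\cdot\nabla_xu_\delta-\delta r^{-1}(\nabla V)(x/r)\cdot\nabla_vu_\delta=0,\qquad u_\delta|_{t=0}=u_0 ,
\end{equation}
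obtained by transporting $u_0$ along the characteristics. For the power law, the Boltzmann--Grad scaling is $\delta=r^{k/(d-1)}\to0$. We only assume that $r\to0$ as $\delta\to0$. This also covers the logarithmic correction that is used for Coulomb forces.

\subsection{Kinetic equations}
The candidate limits of \eqref{scaled} have the form
\begin{equation}\label{kinetic}
\partial_tu+v\cdot\nabla_xu=\cI(u),\qquad u|_{t=0}=u_0 .
\end{equation}
When $s:=\frac{d-1}{2k}<1$, the Boltzmann operator of the power law is
\begin{equation}\label{boltz}
\cI(u)(v)=|v|^{1-4s}\int_{\SS^{d-1}}B\Big(\frac v{|v|}\cdot\theta\Big)\big(u(|v|\theta)-u(v)\big)d\theta,
\end{equation}
with $B(c)$ of order $(1-c)^{-\frac{d-1}2-s}$ near $c=1$.

More generally, we call $\cI$ a \emph{collision operator} if it generates a symmetric Markov process that conserves $|v|$ and whose mean velocity at time $t$ is $e^{-\nu(|v_0|)t}v_0$, with $\nu>0$. This includes \eqref{boltz}, all nonzero isotropic linear Boltzmann operators with cutoff, the fractional Laplacians of \cite{BP}, and the linear Landau operator. The solution to \eqref{kinetic} is the law of the position and velocity of this process. As in \cite{BP}, we compare measures in the distance
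\[
\mathcal W^1(\mu_1,\mu_2):=\sup\Big\{\int\psi\,(\mu_1-\mu_2)\;:\;\|\psi\|_\infty\leq1,\ \mathrm{Lip}(\psi)\leq1\Big\}.
\]

\subsection{Pencil-beam coordinates}\label{subsec:coord}
A \emph{channel} is a pair $(n,\theta)$, where $n\in\cL^*$ is primitive and $\theta\in\SS^{d-1}$ is orthogonal to $n$. All scatterers lie on the planes $n\cdot x\in\ZZ$. We set
\[
N:=|n|,\qquad \hat n:=n/N,\qquad \epsilon:=(\delta N^{k-d})^{1/2}.
\]
The number $\epsilon$ is the aperture of the beam. For a reference speed $\lambda\in[1,2]$, the \emph{pencil-beam coordinates} are defined by
\begin{equation}\label{coord}
x=N^{-1}\big((y+\tfrac12)\hat n+X+\epsilon^{-1}T\theta\big),\qquad
v=\epsilon(p\hat n+Q)+(\lambda+\epsilon^2E)\theta ,
\end{equation}
with $X,Q\in\{n,\theta\}^\perp$. These two variables are absent when $d=2$. We write $Y=(y,X)$ and $P=(p,Q)$. In the time variable $N\epsilon t$, the motion has the Hamiltonian
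\begin{equation}\label{scaledH}
\epsilon^{-2}\big(H_\delta-\tfrac12\lambda^2\big)=\lambda E+\tfrac12(\epsilon E)^2+\tfrac12|P|^2+N^{d-k}V ,
\end{equation}
with $(P,E)$ conjugate to $(Y,T)$.

Suppose that we average $V$ over each plane $y=\mathrm{const}$ and let $\epsilon\to0$ and $N\to\infty$. The Liouville equation then becomes a Fermi pencil-beam equation with a restoring force in place of the diffusion,
\begin{equation}\label{fermi}
\lambda\partial_T\mathcal U+P\cdot\nabla_Y\mathcal U-U'(y)\partial_p\mathcal U=0
\end{equation}
(we wrote its stationary form), and its characteristics are integrable.

The channels with $N$ of order $K$ occupy a fraction of order $\epsilon K^d$ of all directions. We must therefore take $K$ of order $\delta^{-1/(k+d)}$. At that scale the error in \eqref{fermi} does not vanish as $\delta\to0$. It does not even stay bounded, since each scatterer acts as a kick of duration $\epsilon$ in the variable $T$. Most of the proof consists in turning these kicks into a small analytic perturbation.

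\subsection{Main results}
Let $\cK_\delta\subset\TT\times\RR^d$ be the set of points whose orbit is quasi-periodic and satisfies
\begin{equation}\label{defK}
|v_t-v_{t'}|\leq\delta^{\frac d{2(k+d)}}\qquad\text{for all }t,t'\in\RR .
\end{equation}
Here quasi-periodic means a continuous image of a linear motion on a torus. The set $\cK_\delta$ is Suslin, hence Lebesgue measurable. Let
\[
F_\delta(v):=\mathrm{meas}\{x\in\TT:(x,v)\in\cK_\delta\}\in[0,1].
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $k>0$, and let $V$ be given by \eqref{ewald}--\eqref{profile}. Every weak-$*$ limit point $F$ of $F_\delta$ in $L^\infty(\RR^d)$, as $\delta\to0$, is positive almost everywhere. If $k\neq d-2$, then $F\geq c$ for a constant $c=c(d,\cL,k,b)>0$.
\end{theorem}

In the next two results, $u_0$ is any probability density on $\RR^d\times\RR^d$.

\begin{theorem}[Persistence of the ballistic solution]\label{thm:ballistic}
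Along any sequence $\delta\to0$ such that $F_\delta\rightharpoonup F$,
\[
\liminf\int\psi\,u_\delta(t)\,dxdv\geq\int\psi(x,v)\,F(v)\,u_0(x-tv,v)\,dxdv
\]
for all $t\in\RR$ and all bounded Lipschitz $\psi\geq0$. In particular, if $k\ne d-2$, every weak limit point of $u_\delta(t)$ is at least $c\,u_0(x-tv,v)$.
\end{theorem}

\begin{theorem}[Failure of the kinetic equations]\label{thm:failure}
Let $u$ solve \eqref{kinetic} for any collision operator. There exist $m_0,t_0>0$ such that
\[
\liminf_{\delta\to0}\mathcal W^1\big(u_\delta(t),u(t)\big)\geq m_0\qquad\text{for all }t\geq t_0 .
\]
\end{theorem}

By scaling, $\delta\to0$ is also the high-energy limit of a fixed crystal. Theorem \ref{thm:main} thus shows that quasi-periodic motions of $H_1$ fill a fraction of $\TT\times\{|v|\leq R\}$ that is bounded below as $R\to\infty$. Repulsion is essential, since planar lattices of attractive $1/|x|$ singularities are ergodic at high energy \cite{Kn}. We do not determine the limiting motion of the particles outside $\cK_\delta$, nor the best value of $c$.

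We write $A\lesssim B$ when $A\leq CB$ with $C$ depending only on $d,\cL,k$ and $b$, and $A\asymp B$ when $A\lesssim B\lesssim A$. Constants denoted by $c$ and $C$ have the same dependence. We set $\langle\tau\rangle=(1+\tau^2)^{1/2}$.

Section \ref{sec:potential} estimates the potential in pencil-beam coordinates. Section \ref{sec:beam} proves the stability of one beam under an arithmetic condition on its channel. Section \ref{sec:super} finds enough such channels and superposes the beams. The appendix contains the proof of a smoothing lemma.

\section{Analysis of the potential in a channel}\label{sec:potential}

\subsection{Fourier expansion}
Fix a channel $(n,\theta)$. Since $n$ is primitive, the slab $|y|<1/2$ modulo $\cL\cap n^\perp$ is a subset of $\TT$ of full measure. On it, $dx$ is the product of $dy$ and the normalized measure on the torus of the variables $(X,T)$.

For $m\in\cL^*$ we write
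\begin{equation}\label{freq}
m/N=\beta\hat n+\xi'+\epsilon\tau\theta,\qquad \xi'\in\{n,\theta\}^\perp,\qquad\rho:=|m|/N .
\end{equation}
Then $m\cdot x=\beta(y+\frac12)+\xi'\cdot X+\tau T$. The set $\mathcal M$ of those $m$ with $-\frac12<\beta\leq\frac12$ is a system of representatives of $\cL^*/\ZZ n$. The map $m\mapsto\xi=(\xi',\tau)$ is a bijection from $\mathcal M$ onto the lattice $\Gamma\subset\RR^{d-1}$ of frequencies of the $(X,T)$-torus.

We introduce the theta function
\begin{equation}\label{theta}
G_\beta(y,\mu):=\sum_{j\in\ZZ}e^{-\pi(\beta+j)^2/\mu}e^{2\pi i(\beta+j)(y+\frac12)}
=\sqrt\mu\sum_{l\in\ZZ}e^{-\pi\mu(y+\frac12-l)^2}e^{2\pi i\beta l},
\end{equation}
where the second equality is Poisson's formula, and the \emph{planar potential}
\begin{equation}\label{defU}
U(y):=b_\infty\int_0^\infty\mu^{\frac{k-d}2-1}\big(G_0(y,\mu)-G_0(0,\mu)\big)d\mu .
\end{equation}
Let $k_0:=\min\{k,1/2\}$.

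\begin{lemma}\label{lem:fourier}
For $|y|\leq1/8$ and a constant $C_n$ we have
\[
N^{d-k}V=C_n+U_n(y)+\sum_{m\in\mathcal M\setminus\{0\}}W_m(y)e^{2\pi i(\xi'\cdot X+\tau T)} .
\]
The functions $U,U_n,W_m$ are holomorphic near the complex disc $|y|\leq1/8$. On this disc, $U_n\to U$ uniformly as $N\to\infty$, and there is $c_0>0$ such that
\begin{equation}\label{Wbound}
\rho|W_m|+|W_m'|\lesssim\rho^{k_0+1-d}e^{-c_0\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Poisson's formula to the sum in \eqref{ewald}, replace $\mu$ by $N^2\mu$, and group the frequencies $m+jn$, $j\in\ZZ$. For $m\in\mathcal M\setminus\{0\}$ this gives
\[
W_m(y)=\int_0^\infty b(N^2\mu)\,\mu^{\frac{k-d}2-1}e^{-\pi(\rho^2-\beta^2)/\mu}\,G_\beta(y,\mu)\,d\mu .
\]
The function $U_n$ is given by \eqref{defU}, with $b(N^2\mu)$ under the integral in place of $b_\infty$.

Let $y$ be complex and near the disc. For $\mu\geq1$ we use the second series in \eqref{theta}, in which $\mathrm{Re}\,(y+\frac12-l)^2\gtrsim\langle l\rangle^2$. For $\mu\leq1$ we use the first series, in which $|\beta+j|\geq|\beta|$. In both cases
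\[
|\partial_y^iG_\beta(y,\mu)|\lesssim\mu^{i/2}e^{-c\beta^2/\mu-c\mu},\qquad i=0,1 .
\]
Since $N\rho=|m|\gtrsim1$, condition \eqref{profile} gives $|b(N^2\mu)|e^{-c\rho^2/(2\mu)}\lesssim1$. Hence, with a smaller $c$,
\[
|\partial_y^iW_m|\lesssim\int_0^\infty\mu^{\frac{k_0+i-d}2-1}e^{-c\rho^2/\mu-c\mu}d\mu\lesssim\rho^{k_0+i-d}e^{-c_0\rho}.
\]
In the last step we used $\rho^2/\mu+\mu\geq2\rho$ and $k_0+i-d<0$.

The same two series give $|G_0(y,\mu)-G_0(0,\mu)|\lesssim e^{-c/\mu-c\mu}$. So $U_n\to U$ by dominated convergence.
\end{proof}

\subsection{Properties of the planar potential}

\begin{lemma}\label{lem:planar}
The function $U$ is even and analytic on $(-\frac12,\frac12)$, and $U''(0)>0$. If $k\neq d-2$, the period of the small oscillations of $\frac12p^2+U(y)$ is not constant on any interval of energies.
\end{lemma}

\begin{proof}
Analyticity follows from \eqref{theta} as above. With $z=e^{-\pi/\mu}$, Jacobi's triple product reads
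\[
G_0(y,\mu)=\prod_{l\geq1}(1-z^{2l})\big(1-2z^{2l-1}\cos(2\pi y)+z^{4l-2}\big).
\]
Each factor is positive and even, and has a nondegenerate global minimum at $y=0$. Thus $U$ is even, $U''(0)>0$, and the integrand in \eqref{defU} is nonnegative.

The period is an analytic function of the energy. If it is constant on an interval, it is constant for all small energies. An even potential well is determined by its period function, by Abel inversion \cite[\S12]{LL}. So in that case $U$ is a multiple of $y^2$.

This is impossible for $k\geq d-1$. Indeed, $G_0(\frac12,\mu)\geq\sqrt\mu$, and Fatou's lemma gives $U(y)\to\infty$ as $y\to\frac12$. For $k<d-1$, the $j$-th Fourier coefficient of $U$, $j\ne0$, is a fixed positive multiple of $(-1)^j|j|^{k-d}$. These are proportional to the coefficients of $y^2$ only if $k=d-2$.
\end{proof}

\section{Stability analysis for narrow beams}\label{sec:beam}

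We fix $q\in(1,8/7]$ so close to $1$ that $a:=q(d-1-k_0)$ belongs to $(0,d-1)$. The distance of a channel from further resonances is measured by
\begin{equation}\label{defS}
\cS(n,\theta):=\sum_{m\in\cL^*\setminus\ZZ n}\Big(\frac{|m|}N\Big)^{-a}e^{-\frac{c_0|m|}{2N}}\Big\langle\frac{m\cdot\theta}{N\epsilon}\Big\rangle^{-q}.
\end{equation}
In the notation \eqref{freq}, the general term is $\rho^{-a}e^{-c_0\rho/2}\langle\tau\rangle^{-q}$.

\begin{proposition}\label{prop:beam}
For every $\eta>0$ there is $\varsigma>0$ with the following property. Suppose that $N^{-1}+\epsilon+\cS(n,\theta)\leq\varsigma$. Then there is a set $\Lambda\subset[1,2]$ of measure at least $1-\eta$, equal to $[1,2]$ if $k\neq d-2$, and for each $\lambda\in\Lambda$ a set $\mathcal B(n,\theta,\lambda)\subset\TT\times\RR^d$ of volume $\gtrsim\epsilon^{d+1}$, such that every orbit starting in $\mathcal B(n,\theta,\lambda)$ is quasi-periodic and satisfies:
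\begin{enumerate}
\item[(a)] $|v_t-\lambda\theta|\lesssim\epsilon^{7/8}$ for all $t\in\RR$;
\item[(b)] the time average $\bar v$ of $v_t$ is nonzero, and $\big|\bar v/|\bar v|-\theta\big|\lesssim\epsilon$;
\item[(c)] $|H_\delta-\frac12\lambda^2-\epsilon^2C_n|\lesssim\epsilon^2$.
\end{enumerate}
The implicit constants do not depend on $\eta$.
\end{proposition}

In this section $\epsilon$ and $\cS=\cS(n,\theta)$ are small. A nonzero $\xi\in\Gamma$ with $|\xi|\leq2$ would have $\rho\leq3$, and would contribute an amount $\gtrsim1$ to $\cS$. Therefore
\begin{equation}\label{sep}
|\xi|\geq2\qquad\text{for all }\xi\in\Gamma\setminus\{0\}.
\end{equation}

\subsection{Integration of the kicks}
Let $Z:=(y,P,\epsilon E)$, $r_0:=1/100$ and $\sigma:=\min\{1/4,c_0/16\}$. We expand functions in Fourier--Taylor series,
\[
g=\sum_{\bj=(\alpha,\xi)\in\mathbb N_0^{d+1}\times\Gamma}g_\bj\,(Z/r_0)^\alpha e^{2\pi i(\xi'\cdot X+\tau T)},
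\]
and we set
\[
[\bj]:=1+|\alpha|+|\xi'|+\epsilon|\tau|,\qquad\|g\|_l:=\big\|\big(e^{4\sigma[\bj]}g_\bj\big)_\bj\big\|_{\ell^l}.
\]
These norms decrease as $l$ increases. Since $[\,\cdot\,]$ is subadditive, Young's inequality gives
\begin{equation}\label{young}
\|gh\|_{4/3}\leq\|g\|_{8/7}\|h\|_{8/7}.
\end{equation}
By \eqref{sep}, for each $c>0$ and with a constant depending also on $c$,
\begin{equation}\label{count}
\sum_\bj e^{-c|\alpha|-c|\xi'|-cs|\tau|}\lesssim s^{-1},\qquad0<s\leq1 .
\end{equation}
Taking $s=\epsilon$ and using H\"older's inequality, we get
\begin{equation}\label{sup}
|g|\lesssim\epsilon^{-1/8}\|g\|_{8/7}\qquad\text{for }|Z|_\infty\leq r_0\text{ and real }(X,T).
\end{equation}

We split the sum in Lemma \ref{lem:fourier} as $W^<+W^>$, according to whether $|\tau|<1$ or $|\tau|\geq1$, and we define
\[
A:=\sum_{m\in\mathcal M,\ |\tau|\geq1}\frac{W_m(y)}{2\pi i\lambda\tau}e^{2\pi i(\xi'\cdot X+\tau T)},\qquad\text{so that}\quad\lambda\partial_TA=W^> .
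\]
We make the canonical substitution
\begin{equation}\label{gauge}
(P,E)\mapsto(P-\nabla_YA,\;E-\partial_TA)
\end{equation}
in \eqref{scaledH} and drop the constant $C_n$. The result is
\[
\cH=\lambda E+\cN+f,\qquad\cN:=\tfrac12(\epsilon E)^2+\tfrac12|P|^2+U(y),
\]
where
\[
f=(U_n-U)+W^<-P\cdot\nabla_YA+\tfrac12|\nabla_YA|^2-\lambda^{-1}(\epsilon E)(\epsilon W^>)+\tfrac12\lambda^{-2}(\epsilon W^>)^2 .
\]
Squared lengths are read as sums of squares, so that $f$ is holomorphic in $\lambda$. We allow $\lambda$ to range over the complex disc $|\lambda-\frac32|<1$.

\begin{lemma}\label{lem:gauge}
We have $\|W^<\|_q+\|\nabla_YA\|_q+\|\epsilon W^>\|_q\lesssim\cS^{1/q}$. Consequently $\|f\|_{4/3}\to0$ as $N^{-1}+\cS\to0$, uniformly in $\epsilon$ and $\lambda$.
\end{lemma}

\begin{proof}
We claim that, for $|y|\leq1/8$, the $m$-th Fourier coefficient of each of the three functions is
\[
\lesssim\rho^{k_0+1-d}e^{-c_0\rho}\langle\tau\rangle^{-1}.
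\]
For $\nabla_YA$ this follows from \eqref{Wbound} and $|\xi'|\leq\rho$. For $\epsilon W^>$ it follows from \eqref{Wbound} and $\epsilon\leq\rho/|\tau|$. For $W^<$ we use \eqref{sep}, which gives $\rho\geq|\xi'|\geq1$ when $|\tau|<1$.

By Cauchy's estimate, the Fourier--Taylor coefficients satisfy the same bound with an extra factor $(8r_0)^{|\alpha|}$. Moreover $e^{4\sigma[\bj]}\lesssim e^{|\alpha|}e^{c_0\rho/2}$ and $8er_0<1$. Summing the $q$-th powers gives the first statement.

The second follows from the first, from \eqref{young}, and from $\|U_n-U\|_1\to0$, which is a consequence of Lemma \ref{lem:fourier}.
\end{proof}

\subsection{Smoothing in the direction of propagation}
The norm $\|f\|_{4/3}$ only controls a complex strip of width $O(\epsilon)$ in $T$. The next lemma produces a strip of fixed width. Its proof, in Appendix \ref{app}, uses Treschev's method of continuous averaging \cite{TZ}. A related elimination of nonresonant modes appears in Koch's renormalization scheme \cite{Ko}.

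\begin{lemma}\label{lem:smooth}
There is $c_1>0$ such that the following holds whenever \eqref{sep} is satisfied and $\varepsilon_f:=\sup_\lambda\|f\|_{4/3}\leq c_1$. There is a function $f^*$, real for real arguments, that is holomorphic and satisfies $|f^*|\lesssim\varepsilon_f$ on
\[
|Z|_\infty<r_0,\qquad|\mathrm{Im}\,(X,T)|<c_1,\qquad|\lambda-\tfrac32|<1 .
\]
For real $\lambda$, there is an injective canonical map $\Phi$ from the real domain $|Z|_\infty\leq r_0/2$ into $|Z|_\infty\leq r_0$, which moves $(Z,X,T)$ by $O(\varepsilon_f)$ and satisfies
\[
\cH\circ\Phi=\lambda E+\cN+f^* .
\]
\end{lemma}

\subsection{Quasi-periodic beams}
We use the KAM theorem under R\"ussmann's nondegeneracy condition.

\begin{theorem}[\cite{Ru,Se,XYQ}]\label{thm:kam}
Let $D\subset\RR^l$ be bounded, open and convex, and let $h_0$ be real-analytic near $\bar D$. Assume that $\nabla h_0(D)$ is not contained in a hyperplane through the origin. Let $h_j$ be real-analytic Hamiltonians that converge to $h_0$ uniformly on a fixed complex neighborhood of $(\RR^l/\ZZ^l)\times\bar D$. Then, outside a set whose measure tends to zero, every point of $(\RR^l/\ZZ^l)\times D$ lies on an invariant torus of $h_j$ with quasi-periodic motion. On these tori the actions oscillate by $o(1)$.
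\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:beam}]
\noindent\emph{Normal form.} By Lemmas \ref{lem:gauge} and \ref{lem:smooth}, the Hamiltonian is canonically equivalent to
\[
\cH^*=\lambda E+\tfrac12|Q|^2+\tfrac12p^2+U(y)+\big(\tfrac12\epsilon^2E^2+f^*\big).
\]
For $|E|<3$, the last bracket tends to zero as $\varsigma\to0$, uniformly on a fixed complex domain.

By Lemma \ref{lem:planar}, the oscillator $\frac12p^2+U(y)$ has analytic action-angle variables near an annulus $I_1\leq I\leq I_2$ contained in $\{|y|,|p|<r_0/4\}$. Its energy is a function $h(I)$ with $h'\neq0$. The unperturbed Hamiltonian and the domain of the actions are then
\[
h_0=h(I)+\tfrac12|Q|^2+\lambda E,\qquad D=\{I_1<I<I_2,\ |Q|<r_0/4,\ |E|<1\}.
\]

\smallskip\noindent\emph{Reduction to a compact family of tori.} The lattices $\Gamma$ do not form a compact family, so we pass to a covering. Choose a reduced basis $\xi_1,\dots,\xi_{d-1}$ of $\Gamma$, so that $|\det(\xi_i/|\xi_i|)|\gtrsim1$. By \eqref{sep}, the vectors $\xi_i/\lfloor|\xi_i|\rfloor$ have lengths in $[1,2]$. They are the rows of a matrix $B$ in a fixed compact subset of $GL_{d-1}(\RR)$, and they generate a lattice that contains $\Gamma$.

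Thus $\cH^*$ lifts to a finite covering on which the angles are $B(X,T)\in\RR^{d-1}/\ZZ^{d-1}$ and the conjugate actions are $(B^{\top})^{-1}(Q,E)$. The covering map sends quasi-periodic orbits to quasi-periodic orbits, and does not decrease the normalized measure of a set.

\smallskip\noindent\emph{The case $k\neq d-2$.} We claim that, for small $\varsigma$ and every $\lambda\in[1,2]$, at least half of the points with actions in $D$ have quasi-periodic orbits contained in $\{|Z|_\infty\leq r_0/2,\ |E|\leq2\}$.

If not, there is a sequence of counterexamples along which $\varsigma\to0$ and both $B$ and $\lambda$ converge. In the new angles and actions, the Hamiltonians converge to an integrable one on a fixed complex neighborhood of a slightly larger domain of actions. Up to an invertible linear map, the limiting frequency map is
\[
(I,Q,E)\mapsto(h'(I),Q,\lambda).
\]
By Lemma \ref{lem:planar}, $h'$ is not constant. Hence the image lies in no hyperplane through the origin, and Theorem \ref{thm:kam} gives a contradiction.

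\smallskip\noindent\emph{The case $k=d-2$.} We regard $\lambda\in(1,2)$ as one more action, whose angle does not appear in $\cH^*$. Then $\lambda$ is conserved, and the other equations of motion are unchanged. The frequency map becomes
\[
(I,Q,E,\lambda)\mapsto(h'(I),Q,\lambda,E).
\]
Its image lies in no hyperplane through the origin, because $h'\neq0$. By the same argument, the exceptional set has relative measure at most $\eta/2$ when $\varsigma$ is small. By Fubini's theorem, the claim above holds for all $\lambda$ outside a set of measure at most $\eta$.

\smallskip\noindent\emph{Return to the original variables.} Let $\mathcal B(n,\theta,\lambda)$ be the image of the set given by the claim under the covering map, $\Phi$, \eqref{gauge} and \eqref{coord}. Canonical maps preserve volume, and $dv=\epsilon^{d+1}dPdE$. So this set has volume $\gtrsim\epsilon^{d+1}$.

By \eqref{sup} and Lemma \ref{lem:gauge}, the substitution \eqref{gauge} changes $P$ and $\epsilon E$ by $O(\epsilon^{-1/8})$. With \eqref{coord} this gives (a).

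Along the orbits of $\cH^*$, the variable $y$ is bounded, $\dot X=O(1)$ and $\dot T\geq1/2$. The map $\Phi$ moves $(Y,T)$ by a bounded amount, and \eqref{gauge} does not move these variables. Hence the time averages of $\dot Y$ and $\dot T$ are unchanged. By \eqref{coord}, the transversal and longitudinal components of $v$ are $\epsilon\dot Y$ and $\dot T$. This gives (b).

Finally, $\cH^*=O(1)$ on these orbits, which is (c).
\end{proof}

\section{Superposition of pencil-beams}\label{sec:super}

\subsection{Selection of the channels}
For a parameter $\gamma\in(0,1]$ we define $K$ by
\begin{equation}\label{defgamma}
\delta K^{k+d}=\gamma^2 .
\end{equation}
We keep $\gamma$ fixed while $\delta\to0$, so that $K\to\infty$. A channel with $N\asymp K$ has aperture $\epsilon\asymp\gamma K^{-d}$. With $w(\rho):=\rho^{-a}(1+\rho)^{-d}$, we set
\[
\cD_K(\theta):=\sum_{m\in\cL^*\setminus\{0\}}w(|m|/K)\,\langle K^{d-1}m\cdot\theta\rangle^{-q},\qquad\theta\in\SS^{d-1}.
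\]

\begin{lemma}\label{lem:mean}
There is a constant $C_0$ such that the sets $\cG_K:=\{\cD_K\leq2C_0\}$ satisfy
\[
\liminf_{K\to\infty}\int_{\cG_K}g\,d\theta\geq\frac12\int_{\SS^{d-1}}g\,d\theta\qquad\text{for all continuous }g\geq0 .
\]
\end{lemma}

\begin{proof}
For $m\ne0$, let $\tilde g(m)$ be the integral of $g$ over $\SS^{d-1}\cap m^\perp$. Since $q>1$,
\[
R\int_{\SS^{d-1}}g(\theta)\Big\langle R\,\frac m{|m|}\cdot\theta\Big\rangle^{-q}d\theta\longrightarrow c_q\,\tilde g(m)\quad\text{as }R\to\infty,\qquad c_q:=\int_\RR\langle\tau\rangle^{-q}d\tau,
\]
uniformly in $m$. We apply this with $R=K^{d-1}|m|\gtrsim K^{d-1}$ and obtain
\[
\int g\,\cD_K\,d\theta=K^{-d}\sum_{m\neq0}\frac{w(|m|/K)}{|m|/K}\big(c_q\tilde g(m)+o(1)\big)\longrightarrow c_q\int_{\RR^d}\frac{w(|\zeta|)}{|\zeta|}\tilde g(\zeta)\,d\zeta .
\]
The Riemann sums converge because $w(|\zeta|)/|\zeta|$ is radially decreasing, and integrable since $a+1<d$. The limit is invariant under rotations of $g$, so it equals $C_0\int g$ for some $C_0>0$. Markov's inequality concludes the proof.
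\end{proof}

The next lemma places a good channel near every direction of $\cG_K$. It uses the volume-preserving stretching of a lattice that is standard in the theory of the periodic Lorentz gas \cite{MS1}.

\begin{lemma}\label{lem:select}
For large $K$ and every $\theta_0\in\cG_K$, there is a channel $(n,\theta)$ with
\[
N\asymp K,\qquad|\theta-\theta_0|\lesssim K^{-d},\qquad\cS(n,\theta)\lesssim\gamma .
\]
\end{lemma}

\begin{proof}
For a unit vector $e$, let $R_e$ be the linear map that multiplies $e$ by $K^{d-1}$ and $e^\perp$ by $K^{-1}$. It has determinant one, and
\begin{equation}\label{Rnorm}
|R_em|\asymp|m|/K+K^{d-1}|m\cdot e| .
\end{equation}

\smallskip\noindent\emph{Choice of $n$.} We have $\cD_K(\theta_0)\leq2C_0$, and $w(\rho)\to\infty$ as $\rho\to0$. Hence all nonzero vectors of the unimodular lattice $R_{\theta_0}\cL^*$ have length $\gtrsim1$. A reduced basis of this lattice therefore consists of vectors of length $\lesssim1$. Since their determinant is $\pm1$, one of them, say $R_{\theta_0}n$, has a component $\gtrsim1$ in $\theta_0^\perp$.

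Then $n$ is primitive, $N\asymp K$, and $|\hat n\cdot\theta_0|\lesssim K^{-d}$. The normalized projection $\theta_1$ of $\theta_0$ onto $n^\perp$ satisfies $|\theta_1-\theta_0|\lesssim K^{-d}$. By \eqref{Rnorm}, the nonzero vectors of $R_{\theta_1}\cL^*$ also have length $\gtrsim1$.

Let $m\in\cL^*\setminus\ZZ n$, and let $m''$ be its projection onto $\{n,\theta_1\}^\perp$. The vectors $R_{\theta_1}m$ and $R_{\theta_1}n=n/K$ generate a planar lattice without short vectors, so they span a parallelogram of area $\gtrsim1$. Since $|n/K|\lesssim1$, it follows that
\begin{equation}\label{lower}
K^{d-1}|m\cdot\theta_1|+|m''|/K\gtrsim1 .
\end{equation}

\smallskip\noindent\emph{Choice of $\theta$.} Let $\omega$ range over the unit ball of $\{n,\theta_1\}^\perp$, which is a point if $d=2$. Let $\theta(\omega)$ be the normalization of $\theta_1+K^{-d}\omega$. Since $N\epsilon\asymp\gamma K^{1-d}$,
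\[
\frac{|m\cdot\theta(\omega)|}{N\epsilon}\asymp\frac{|\ell_m(\omega)|}\gamma,\qquad\ell_m(\omega):=K^{d-1}m\cdot\theta_1+m''\cdot\omega/K .
\]
By \eqref{lower}, either the affine function $\ell_m$ has slope $\gtrsim1$, or $|\ell_m|\gtrsim1$ on the whole ball. In both cases the average of $\langle\ell_m/\gamma\rangle^{-q}$ over $\omega$ is $\lesssim\gamma$.

Set $t_m:=K^{d-1}|m\cdot\theta_0|$. We also have $|\ell_m|\geq t_m-C|m|/K$. Hence $\langle\ell_m/\gamma\rangle^{-q}\leq(2\gamma/t_m)^q$ whenever $t_m\geq1+2C|m|/K$. Together, the two bounds show that the average of $\langle\ell_m/\gamma\rangle^{-q}$ is
\[
\lesssim\gamma\,(1+|m|/K)^q\,\langle t_m\rangle^{-q}.
\]
We insert this in \eqref{defS}, where the exponential absorbs all powers of $1+|m|/K$. The average of $\cS(n,\theta(\omega))$ is then $\lesssim\gamma\cD_K(\theta_0)\lesssim\gamma$. We take $\theta=\theta(\omega)$ for some $\omega$ at which $\cS$ does not exceed its average.
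\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\eta>0$, and let $\varsigma$ be given by Proposition \ref{prop:beam}. Choose $\gamma$ so small that Lemma \ref{lem:select} gives $\cS\leq\varsigma/2$. The proposition then applies to all channels given by that lemma, once $\delta$ is small.

Choose a maximal $C_1K^{-d}$-separated subset $\{\theta_0^i\}$ of $\cG_K$. It has $\lesssim K^{d(d-1)}$ elements, and the caps of radius $C_1K^{-d}$ around them cover $\cG_K$. Let $(n^i,\theta^i)$ be the corresponding channels, with apertures $\epsilon_i\asymp\gamma K^{-d}$ and sets of speeds $\Lambda_i$. In each $\Lambda_i$ choose a maximal $C_1\epsilon_i^2$-separated subset $\{\lambda_{ij}\}$.

If $C_1$ is a large constant, independent of $\gamma$ and $\eta$, the sets $\mathcal B(n^i,\theta^i,\lambda_{ij})$ are pairwise disjoint. For different $i$ this follows from (b), and for equal $i$ and different $j$ from (c). By (a) and \eqref{defgamma}, the velocity oscillates on their orbits by $O(\delta^{\frac{7d}{8(k+d)}})$. So these sets are contained in $\cK_\delta$ for small $\delta$.

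Let $g\in C_c(\RR^d)$ be nonnegative. By (a) and the uniform continuity of $g$,
\begin{align*}
\int F_\delta\,g\,dv&\gtrsim\sum_{i,j}\epsilon_i^{d+1}g(\lambda_{ij}\theta^i)-o(1)\\
&\gtrsim\gamma^{d-1}\sum_iK^{-d(d-1)}\int_{\Lambda_i}g(\lambda\theta^i)\,d\lambda-o(1)\\
&\gtrsim\gamma^{d-1}\Big(\int_{\cG_K}\int_1^2g(\lambda\theta)\,d\lambda\,d\theta-C\eta\|g\|_\infty\Big)-o(1).
\end{align*}
Lemma \ref{lem:mean} now gives, for every limit point $F$,
\begin{equation}\label{final}
\int Fg\,dv\geq c\gamma^{d-1}\Big(\int_{1\leq|v|\leq2}g\,dv-C\eta\|g\|_\infty\Big),
\end{equation}
with $c$ and $C$ independent of $\gamma$ and $\eta$. By approximation in $L^1$, this extends to indicator functions of measurable subsets of the shell $\{1\leq|v|\leq2\}$.

If $k\neq d-2$, then $\Lambda_i=[1,2]$ and the term containing $\eta$ is absent. Fixing one value of $\eta$, we get $F\geq c\gamma^{d-1}$ on the shell. If $k=d-2$, we take for $g$ the indicator of the part of the shell where $F=0$. By \eqref{final}, this part has measure at most $C\eta$ for every $\eta>0$, so it is a null set.

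Finally, if $(x_t,v_t)$ is an orbit of $H_{4^{-l}\delta}$, then $(x_{2^lt},2^lv_{2^lt})$ is an orbit of $H_\delta$. For each fixed $l\in\ZZ$, the rescaled orbits of our construction still satisfy \eqref{defK} when $\delta$ is small. The conclusion therefore holds on every shell $\{2^l\leq|v|\leq2^{l+1}\}$, with the same constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ballistic}]
Let $\chi_\delta(x,v):=\mathbf 1_{\cK_\delta}(x/r,v)$. This function is $r\cL$-periodic in $x$, with mean $F_\delta(v)$. Since $r\to0$, it converges weak-$*$ to $F(v)$.

By \eqref{defK}, the characteristic of \eqref{scaled} that starts at a point $(x,v)$ with $\chi_\delta=1$ lies at time $t$ within $(1+|t|)\delta^{\frac d{2(k+d)}}$ of $(x+tv,v)$. We discard all other characteristics and get
\[
\int\psi\,u_\delta(t)\,dxdv\geq\int\psi(x+tv,v)\,\chi_\delta\,u_0\,dxdv-o(1).
\]
The result follows by passing to the limit.
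\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:failure}]
Choose $R,v_*>0$ so that $\Omega:=\{|x|\leq R,\ |v|\geq2v_*\}$ has positive mass for $u_0$. By Theorem \ref{thm:main} and weak-$*$ compactness,
\[
2m_0:=\liminf_{\delta\to0}\int_\Omega F_\delta\,u_0\,dxdv>0 .
\]
We use the test function $\psi_t(x):=\min\{1,(|x|-v_*t)_+\}$. For $t\geq(R+1)/v_*$ we have $\psi_t(x+tv)=1$ on $\Omega$. Theorem \ref{thm:ballistic}, applied along subsequences, gives
\[
\liminf_{\delta\to0}\int\psi_t\,u_\delta(t)\,dxdv\geq2m_0 .
\]
For the process associated with \eqref{kinetic}, started at $(x_0,v_0)$, the Markov property gives
\[
\mathbb E|x_t-x_0|^2=2\int_0^t\!\int_0^{t_2}|v_0|^2e^{-\nu(|v_0|)(t_2-t_1)}dt_1dt_2\leq\frac{2|v_0|^2t}{\nu(|v_0|)} .
\]
Thus $x_t/t\to0$ in probability. By dominated convergence, $\int\psi_t\,u(t)\leq m_0$ for all large $t$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:smooth}}\label{app}

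We use the Poisson bracket
\[
\{g,h\}=\nabla_Yg\cdot\nabla_Ph+\partial_Tg\,\partial_Eh-\nabla_Yh\cdot\nabla_Pg-\partial_Th\,\partial_Eg .
\]
The bracket of two Fourier--Taylor monomials with indices $\bj_1,\bj_2$ is a sum of at most $2d$ monomials. Their indices satisfy $[\bj]\leq[\bj_1]+[\bj_2]$ and $\tau=\tau_1+\tau_2$, and their coefficients are $\lesssim[\bj_1][\bj_2]$. This bound is uniform in $\epsilon$, because every $\partial_T$ comes with a $\partial_E$, which produces a factor $\epsilon$.

Let $\cJ$ multiply $g_\bj$ by $\mathrm{sgn}(\tau)/(2\pi i\lambda)$. For real $\lambda$ it preserves real functions. Moreover $\{\lambda E,\cJ g\}_\bj=-|\tau|g_\bj$. We look for Hamiltonians $\cH_s=\lambda E+\cN+g(s)$ such that
\begin{equation}\label{avg}
\partial_s\cH_s=\{\cH_s,\cJ g(s)\},\qquad g(0)=f .
\end{equation}
In integral form this reads $g=g^0+\mathcal Q(\cN+g,g)$, where
\[
g^0_\bj(s):=e^{-s|\tau|}f_\bj,\qquad\mathcal Q(g,h)_\bj(s):=\int_0^se^{-(s-s')|\tau|}\{g,\cJ h\}_\bj(s')\,ds' .
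\]

\smallskip\noindent\emph{Norms.} Let $M\geq1$ be a constant to be chosen, and let $s_0:=(\sigma/M)^2$. For $0<s\leq s_0$ we set
\[
w_\bj(s):=\exp\big((2\sigma-M\sqrt s)[\bj]+\tfrac12s|\tau|\big),\qquad|g|_{i,s}:=\sum_\bj[\bj]^iw_\bj(s)|g_\bj(s)| .
\]
We work in the Banach space of families with continuous coefficients on $(0,s_0]$ and finite norm
\[
\tn g:=\sup_{0<s\leq s_0}\sqrt s\,|g|_{1,s}+M\int_0^{s_0}|g|_{2,s}\frac{ds}{\sqrt s}.
\]

\smallskip\noindent\emph{Estimation of $\mathcal Q$.} For the indices that occur in a bracket we have $w_\bj\leq w_{\bj_1}w_{\bj_2}$. Hence $R:=\{g,\cJ h\}$ satisfies
\[
|R|_{1,s}\lesssim|g|_{2,s}|h|_{1,s}+|g|_{1,s}|h|_{2,s},\qquad\int_0^{s_0}|R|_{1,s}\,ds\lesssim M^{-1}\tn g\,\tn h .
\]
By the definition of the weights,
\[
w_\bj(s)|\mathcal Q(g,h)_\bj(s)|\leq\int_0^se^{-M(\sqrt s-\sqrt{s'})[\bj]}\,w_\bj(s')|R_\bj(s')|\,ds' .
\]
We also have
\[
M[\bj]\int_{s'}^{s_0}e^{-M(\sqrt s-\sqrt{s'})[\bj]}\frac{ds}{\sqrt s}\leq2 .
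\]
It follows, with $C$ independent of $M$, that
\begin{equation}\label{bilinear}
\tn{\mathcal Q(g,h)}\leq3\int_0^{s_0}|R|_{1,s}\,ds\leq CM^{-1}\tn g\,\tn h .
\end{equation}

\smallskip\noindent\emph{Estimation of $\cN$ and $g^0$.} The function $\cN$ does not depend on $(X,T)$, and $|\cN|_{2,s}\lesssim1$. Since $M\sqrt{s_0}=\sigma$, we get $\tn\cN\leq C$, with $C$ independent of $M$. By H\"older's inequality and \eqref{count},
\[
|g^0|_{2,s}\leq\|f\|_{4/3}\Big(\sum_\bj[\bj]^8e^{-8\sigma[\bj]-2s|\tau|}\Big)^{1/4}\lesssim s^{-1/4}\varepsilon_f .
\]
Hence $\tn{g^0}\lesssim M\varepsilon_f$.

\smallskip\noindent\emph{Fixed point.} We now fix $M$ so large that, by \eqref{bilinear}, the map $g\mapsto\mathcal Q(\cN+g,g)$ has Lipschitz constant at most $1/2$ on the unit ball. For small $\varepsilon_f$, the contraction principle gives a solution with $\tn g\leq2\tn{g^0}\lesssim\varepsilon_f$. Like the Picard iterates, it is holomorphic in $\lambda$ and real for real $\lambda$.

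The function $f^*:=g(s_0)$ satisfies
\[
\sum_\bj e^{\sigma[\bj]+s_0|\tau|/2}|f^*_\bj|\lesssim\varepsilon_f .
\]
Since $s_0$ does not depend on $\epsilon$, this is the required bound on a fixed complex domain.

\smallskip\noindent\emph{The canonical map.} Let $\lambda$ be real, and consider the flow $z(s)$ of the Hamiltonian $-\cJ g(s)$ on the real domain $|Z|_\infty\leq r_0$. The variables $(Z,X,T)$ move with speed $\lesssim|g|_{1,s}\lesssim s^{-1/2}\varepsilon_f$. For fixed $\epsilon$, the second derivatives of $\cJ g(s)$ are bounded by a multiple of $|g|_{2,s}$, which is integrable in $s$. The map $\Phi:z(s_0)\mapsto z(0)$ is therefore well defined on $|Z|_\infty\leq r_0/2$. It is injective and canonical, and it moves $(Z,X,T)$ by $O(\varepsilon_f)$.

Since $|\tau|\leq[\bj]/\epsilon$, the series for $\partial_sg$ converges absolutely, with a bound that is integrable on $(0,s_0)$. We may thus differentiate along the flow, and \eqref{avg} gives
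\[
\frac d{ds}\cH_s(z(s))=\partial_s\cH_s-\{\cH_s,\cJ g(s)\}=0 .
\]
Hence $\cH\circ\Phi=\cH_{s_0}=\lambda E+\cN+f^*$. \qed

\end{document}
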